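\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}

\begin{document}

\title{Replica symmetry breaking in a nearest-neighbor spin glass in three and more dimensions.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the spin glass on $\Z^d$, $d\geq 3$, with $q$ states per site and independent Gaussian
nearest-neighbor interactions. We prove that, for large fixed $q$, replica symmetry is broken at all low
temperatures. The overlap distribution has two separated parts and is not self-averaging, and there are
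infinitely many incongruent pure states and ground states. The proof combines a local form of the stability
properties of Gibbs measures with an entropy inequality and a Peierls argument.
\end{abstract}

\section{Introduction and main results.}

The Gibbs measures of mean-field spin glasses are governed by two stability properties, the Aizenman-Contucci
stochastic stability \cite{AC} and the Ghirlanda-Guerra identities \cite{GG}. Panchenko \cite{PU} showed that
together they amount to one statement: a Gaussian field used to tilt the measure looks, from the tilted measure,
like the original field shifted by a constant. This line of work led to the proof of ultrametricity \cite{PUM}
and recently to the Parisi picture for the Sherrington-Kirkpatrick model itself \cite{AL2}.

Both properties have versions for short-range models (see \cite{CG}). However, they are also satisfied by a
constant overlap, so they leave open the basic question of whether replica symmetry breaking occurs in finite
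dimensions at all. The droplet theory \cite{FH} predicts that it does not, and the competing scenarios are
reviewed in \cite{NS}. The same question is central to the theory of structural glasses, where the ideal glass
of \cite{KTW} is a phase with one step of replica symmetry breaking; see \cite{AB} and \cite{YM} for arguments
for and against its existence. Rigorous results in this direction have required an additional limit, such as a
diverging range of interaction \cite{FT} or couplings whose spread diverges with the volume \cite{NS94}.
In this paper we prove replica symmetry breaking for a fixed nearest-neighbor model with i.i.d. couplings.

Let $d\geq 3$, let $V=(\Z/L\Z)^d$ be the torus with side $L=2^K$, and let $E$ be the set of its
nearest-neighbor edges. The spins take values in $\Z_q=\Z/q\Z$. For $\sigma\in\Z_q^V$ and an edge $e=(x,y)$ we
write $\sigma_e=(\sigma_x,\sigma_y)$, and we consider the Hamiltonian
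\begin{equation}
H(\sigma)=\sum_{e\in E} g_e(\sigma_e),
\label{Ham}
\end{equation}
where $g_e(a,a')$ are independent standard Gaussian variables for $e\in E$ and $a,a'\in\Z_q$.
If $q=2^k$, this is a model with $k$ Ising spins at each site, in which each edge carries an independent Gaussian
coupling for every product of the spins at its ends. It is a lattice version of the random energy model. Its
one-dimensional case was studied in \cite{FPR}, and the limit $q\to\infty$ with $L$ fixed falls within the framework of
\cite{BK}. We are interested in the thermodynamic limit $L\to\infty$ with $q$ fixed.

The Gibbs measure is $\mu(\sigma)=Z^{-1}\exp\beta H(\sigma)$. We denote by $(\sigma^l)_{l\geq1}$ an i.i.d. sample
from $\mu$ and by $\la\cdot\ra$ the average over this sample. The site and edge overlaps are
$$
Q_{l,l'}=\frac{1}{|V|}\sum_{x\in V}I(\sigma^l_x=\sigma^{l'}_x),\qquad
R_{l,l'}=\frac{1}{|E|}\sum_{e\in E}I(\sigma^l_e=\sigma^{l'}_e).
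$$
Notice that $2Q_{1,2}-1\leq R_{1,2}\leq Q_{1,2}$ and that the covariance of $H$ is $|E|R_{1,2}$. Let
$$
\beta_c=\sqrt{\frac{2\log q}{d}}\quad\mbox{ and }\quad m=\min\Bigl(1,\frac{\beta_c}{\beta}\Bigr).
$$
Our main result is the following.

\begin{theorem}\label{Th1}
Let $d\geq3$ and $\delta\in(0,1)$. There exist $c=c(d)>0$ and $q_0=q_0(d,\delta)$ such that, for all $q\geq q_0$ and
$\beta\in[\beta_c/2,\infty)$, with $\eps=q^{-c}$,
\begin{equation}
\lim_{L\to\infty}\e\la I(\eps<Q_{1,2}<1-\eps)\ra=0
\label{gap}
\end{equation}
and
\begin{equation}
\limsup_{L\to\infty}\bigl|\e\la I(Q_{1,2}\leq\eps)\ra-m\bigr|\leq\delta m.
\label{weight}
\end{equation}
\end{theorem}
Thus, two replicas agree either almost everywhere or almost nowhere, and at low temperature both cases have
positive probability. This is not caused by a symmetry of the Hamiltonian, which almost surely has none.
The Ghirlanda-Guerra identities then give the usual features of one-step replica symmetry breaking.

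\begin{theorem}\label{Th2}
If $q\geq q_0(d,\delta)$ and $\beta\geq(1+\delta)\beta_c$ then $\liminf_{L\to\infty}\mathrm{Var}\la R_{1,2}\ra>0$.
Moreover, if $m\in(0,1)$ is fixed and we let first $L\to\infty$ along any subsequence and then $q\to\infty$,
the array $(Q_{l,l'})$ converges in distribution to $(I(\alpha^l=\alpha^{l'}))$, where $(\alpha^l)$ is an
i.i.d. sample from weights with the Poisson-Dirichlet distribution $PD(m)$.
\end{theorem}
Next, consider the interaction (\ref{Ham}) on all of $\Z^d$. A pure state is an extremal Gibbs state, and a ground state is a
configuration for which no change of finitely many spins increases $H$. Two states are called incongruent if they
differ on a set of edges of positive density. For small $\beta$ the Gibbs state is unique \cite{BD}.

\begin{theorem}\label{Th3}
Let $q\geq q_0(d,\delta)$ and $\beta\geq(1+\delta)\beta_c$. With probability one, for every $k\geq1$ there exist
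$k$ pure states on $\Z^d$ such that independent samples from two different ones agree on a set of density
at most $\eps$, while independent samples from the same one agree on a set of lower density at least $1-2\eps$.
With probability one, for every $k\geq1$ there also exist $k$ ground states any two of which agree on a set of density at most $\eps$.
\end{theorem}
To our knowledge, these are the first results of this kind for a finite-range model on $\Z^d$ with i.i.d. disorder.
We need $q$ to be large, and we prove nothing about the Edwards-Anderson model with two spin values. We also do not
decide whether, for fixed $q$, the overlap has further structure inside $[0,\eps]$.

The proof is a Peierls argument for the boundary of the set where two replicas disagree. The difficulty is that the
two sides of this boundary are not related by a symmetry and their free energies cannot be computed, while any error
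of the order of the volume would destroy the argument. In Section \ref{SecT} we cancel the volume terms exactly, using
Shearer's inequality \cite{CGFS} for the information that the disorder carries about the spins. What remains is a positive
surface tension. Its fluctuations act as a random field, as anticipated in the physics literature \cite{BCTT}, and
in Section \ref{SecP} we control them by the coarse-graining developed for the random field Ising model
in \cite{FFS} and \cite{DZ}. This is where $d\geq3$ is used. The spin-flip symmetry on which \cite{DZ} relies is
replaced by a finite-volume counterpart of the property in \cite{PU}: the disorder seen from a Gibbs sample is a
deterministic shift plus fluctuations that are at most Gaussian. This follows from a log-concavity observation
that was used for the Sherrington-Kirkpatrick model by Aronow and Lopatto \cite{AL}.

\section{The disorder seen from a sample.}

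We set $n=\log q$, and we denote by $c,C$ positive constants that depend only on $d$ and may change from line to line.
Unless stated otherwise, $q$ is large, $L\geq q$ and $\beta\geq\beta_c/2$, so that
$$
n\leq C\beta\sqrt{n}.
$$
From now on, $\p$ and $\e$ refer to the joint law of the disorder and the replicas, and $\sigma=\sigma^1$. We write
$\Ent$ for the (conditional) Shannon entropy and $\Inf$ for the mutual information. We call $X$ subgaussian with
variance $\kappa^2$ if $\e e^{\lambda(X-\e X)}\leq e^{\lambda^2\kappa^2/2}$ for all real $\lambda$.

\begin{lemma}\label{Lem1}
Consider finitely many sets $A_i\subseteq V$, real numbers $c_i$ and independent standard Gaussian variables
$z_i(\eta)$, $\eta\in\Z_q^{A_i}$. Sample $\sigma$ with probability proportional to $\exp\sum_i c_iz_i(\sigma_{A_i})$ and let
$\hat z_i(\eta)=z_i(\eta+\sigma_{A_i})$. Then $\sigma$ is uniform and independent of $\hat z$, and the density of
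$\hat z$ with respect to the standard Gaussian measure is
\begin{equation}
\rho(z)=q^{|V|}\Bigl(\sum_{\eta\in\Z_q^V}\exp\sum_i c_i\bigl(z_i(\eta_{A_i})-z_i(0)\bigr)\Bigr)^{-1}.
\label{dens}
\end{equation}
Any $\kappa$-Lipschitz function of $\hat z$ is subgaussian with variance $\kappa^2$.
\end{lemma}
\textbf{Proof.} For fixed $\sigma$, the map $z\to\hat z$ permutes the coordinates, so it preserves the Gaussian
measure, and the Gibbs weight of $\sigma$ equals $q^{-|V|}\rho(\hat z)$. This proves the first statement. Since
$\log\rho$ is concave, the last statement is the Gaussian concentration inequality for uniformly log-concave
measures, which follows from the Bakry-\'Emery criterion and Herbst's argument (see \cite{Ledoux}).
\qed

We will write $\hat g_e(a,a')=g_e((a,a')+\sigma_e)$. By Lemma \ref{Lem1}, the energy $H(\sigma)=\sum_e\hat g_e(0,0)$ has
variance at most $|E|$. Gaussian integration by parts in $\e\la fH(\sigma^1)\ra$ then gives the Ghirlanda-Guerra identities
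for the first power of the overlap: for any function $f$ of $k$ replicas with $|f|\leq1$,
\begin{equation}
\Bigl|\e\la fR_{1,k+1}\ra-\frac1k\e\la f\ra\e\la R_{1,2}\ra-\frac1k\sum_{l=2}^k\e\la fR_{1,l}\ra\Bigr|
\leq\frac{1}{\beta\sqrt{|E|}}.
\label{GG}
\end{equation}
Let us denote the mean energy per edge and the mean entropy per site by
$$
u=\e g_e(\sigma_e),\qquad s=\frac{1}{|V|}\Ent(\sigma\,|\,g).
$$
By symmetry $u$ does not depend on $e$, and
\begin{equation}
\e\log Z=\beta u|E|+s|V|,\qquad \Inf(\sigma;g)=(n-s)|V|.
\label{thermo}
\end{equation}

\begin{lemma}\label{Lem2}
We have $u=\beta\,\p(\sigma^1_e\neq\sigma^2_e)$, and $u/(\beta m)\to1$ as $q\to\infty$, uniformly over $L\geq q$ and
$\beta\geq\beta_c/2$. Moreover, $n-s\geq cn$.
\end{lemma}
\textbf{Proof.} Let us allow all $\beta\geq0$ for the moment. The first statement is Gaussian integration by parts, and it
gives $0\leq u\leq\beta$. The information $\Inf(\sigma;g)$ is the relative entropy of the law of $\hat g$ with respect to the
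standard Gaussian measure, so it is at least $|\e\hat g|^2/2$. Therefore,
\begin{equation}
du^2/2\leq n-s
\label{ns}
\end{equation}
and, in particular, $u\leq\beta_c$.

Now choose the spins one at a time in the lexicographic order, each time maximizing the energy of the
edges that join the new site to earlier ones. The disorder on these edges has not been used before, and all but a
fraction $d/L$ of the sites have at least $d$ earlier neighbors. Hence $\e\max H\geq(1-o(1))\sqrt{2dn}\,|V|$. At
$\beta=\beta_c$ this gives
$$
n+d\int_0^{\beta_c}u(\beta)\,d\beta=\frac{\e\log Z}{|V|}\geq(2-o(1))n,
$$
which means that $\int_0^{\beta_c}(\beta-u(\beta))\,d\beta=o(n)$. Since $u$ is nondecreasing in $\beta$, this integral is
at least $(\beta_0-u(\beta_0))^2/2$ for any $\beta_0\leq\beta_c$. Thus, $u\geq\min(\beta,\beta_c)-o(\sqrt n)$ for all $\beta$.
This proves the second statement, and the last one follows from (\ref{ns}).
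\qed

\section{Surface tension.}\label{SecT}

For $S\subseteq V$, let $\partial S$ be the set of edges with exactly one end in $S$ and let $E(S)$ be the set of edges
with at least one end in $S$. For $e\in\partial S$ we always denote by $x$ its end in $S$ and by $y$ the other end. For
$A\subseteq E$, let $g_A=(g_e)_{e\in A}$ and $H_A(\sigma)=\sum_{e\in A}g_e(\sigma_e)$. Let us attach to each edge $e$ and each of its
ends $x$ new independent standard Gaussian variables $z_{e,x}(a)$, $a\in\Z_q$, and define
$$
K_S(\eta)=\sum_{e\subseteq S}g_e(\eta_e)+\sum_{e\in\partial S}z_{e,x}(\eta_x),\qquad
\Phi(S)=\e_z\log\sum_{\eta\in\Z_q^S}\exp\beta K_S(\eta).
$$
This is the free energy of $S$ with a boundary condition that is unrelated to the disorder. The next lemma shows that it
falls short of the share of $S$ in (\ref{thermo}) by a multiple of the boundary, whatever the shape of $S$.

\begin{lemma}\label{Lem3}
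There exists $\tau=\tau(d)>0$ such that, for all $S\subseteq V$,
$$
\e\Phi(S)\leq\beta u|E(S)|+s|S|-\tau\beta\sqrt n\,|\partial S|.
$$
\end{lemma}
\textbf{Proof.} Let $b=|\partial S|$, $U=V\setminus S$ and $A=E\setminus E(S)$, so that $|A|=d|U|-b/2$.

\emph{Step 1.} We first show that $g_A$ leaves $\sigma_U$ undetermined. Since the $g_e$ are independent, for $e\notin B$
the quantity $\Inf(\sigma;g_e\,|\,g_B)=\Inf((\sigma,g_B);g_e)$ is nondecreasing in $B$. Order the edges uniformly at random
and let $B_e$ be the set of edges that precede $e$. By the chain rule,
$$
\Inf(\sigma;g_A)=\sum_{e\in A}\Inf(\sigma;g_e\,|\,g_{A\cap B_e})\leq\sum_{e\in A}\Inf(\sigma;g_e\,|\,g_{B_e}).
$$
After averaging over the order, each term on the right equals $\Inf(\sigma;g)/|E|=(n-s)/d$, by symmetry. Since $\sigma$
is uniform, we get
\begin{equation}
\Ent(\sigma_U\,|\,g_A)\geq n|U|-\frac{n-s}{d}|A|=s|U|+\frac{n-s}{2d}\,b\geq s|U|+cnb.
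\label{Sh1}
\end{equation}
Let $Y$ be the set of sites of $U$ adjacent to $S$, so that $|Y|\leq b$, and let $U'=U\setminus Y$. By the Markov property of $\mu$,
$$
\Ent(\sigma_U\,|\,g_A,\sigma_Y)=\Ent(\sigma_{U'}\,|\,g,\sigma_{V\setminus U'})\leq s|U'|.
$$
The inequality follows as above from the chain rule, now along a random order of the sites, since conditioning decreases
entropy. Together with (\ref{Sh1}) this gives
\begin{equation}
\Ent(\sigma_Y\,|\,g_A)\geq cnb.
\label{Sh2}
\end{equation}

\emph{Step 2.} Given $\theta\in[0,1]$, replace $g_e(\sigma_e)$ by $\sqrt{1-\theta}\,g_e(\sigma_e)+\sqrt\theta\,z_{e,y}(\sigma_y)$
for each $e\in\partial S$. This keeps the variance of the Hamiltonian and increases its covariance, so by Slepian's inequality it
can only decrease $\e\log Z$. The new partition function is the product of
$$
Z_\theta=\sum_{\xi\in\Z_q^U}\exp\beta\Bigl(H_A(\xi)+\sqrt\theta\sum_{e\in\partial S}z_{e,y}(\xi_y)\Bigr)
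$$
and the corresponding Gibbs average over $\xi$ of the partition function of $S$ with boundary condition $\xi$. For fixed $\xi$,
the latter is independent of the disorder in $Z_\theta$. Its expected logarithm is at least
$\e\Phi(S)-\beta\theta b\sqrt{2n}$, because $1-\sqrt{1-\theta}\leq\theta$ and the expected maximum of $q$ standard Gaussian
variables is at most $\sqrt{2n}$. By Jensen's inequality,
$$
\e\log Z\geq\e\log Z_\theta+\e\Phi(S)-\beta\theta b\sqrt{2n}.
$$
In view of (\ref{thermo}), it remains to find $\theta$ such that
\begin{equation}
\e\log Z_\theta\geq\beta u|A|+s|U|+(\sqrt2\theta+\tau)\beta\sqrt n\,b.
\label{goal}
\end{equation}
Let $\xi$ be a random configuration, coupled with $z$ in any way, such that $(g_A,\xi)$ has the same law as $(g_A,\sigma_U)$.
By the Gibbs variational principle,
\begin{equation}
\e\log Z_\theta\geq\beta u|A|+\beta\sqrt\theta\sum_{e\in\partial S}\e z_{e,y}(\xi_y)+\Ent(\xi\,|\,g_A,z).
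\label{var}
\end{equation}
Taking $\theta=0$ and $\xi=\sigma_U$, we see that (\ref{Sh1}) implies (\ref{goal}) whenever $\beta\leq C\sqrt n$, for any given
constant $C$.

\emph{Step 3.} For larger $\beta$ we convert the entropy (\ref{Sh2}) into energy. Let $p$ be a probability vector on $\Z_q$
and rank the points by decreasing probability. Then $p$ is a mixture of the uniform measures on the first $k$ points.
Choose $k$ according to this mixture and let $a$ be the point among the first $k$ at which an independent standard
Gaussian vector $z$ is largest. Then $a$ has law $p$. Comparing $p$ with the law proportional to the inverse of the rank gives
$\Ent(p)\leq\e\log k+\log(1+n)$ and, therefore,
$$
\e z(a)\geq c\,\e\sqrt{\log k}\geq\frac{c}{\sqrt n}\bigl(\Ent(p)-\log(1+n)\bigr).
$$
We generate the spins $\xi_y$, $y\in Y$, one at a time by this rule. We take for $p$ the conditional law of $\sigma_y$ given
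$g_A$ and the values already generated, and for $z$ the vector $z_{e,y}$ of one edge $e\in\partial S$ at $y$. Then we sample
the rest of $\xi$ from its conditional law. By (\ref{Sh2}), the sum in (\ref{var}) is at least $c\sqrt n\,b$, while by (\ref{Sh1})
$$
\Ent(\xi\,|\,g_A,z)\geq\Ent(\sigma_U\,|\,g_A,\sigma_Y)\geq s|U|-nb.
$$
Choose a constant $\theta$ so small that $2\tau':=c\sqrt\theta-\sqrt2\theta>0$. Then (\ref{goal}) holds with $\tau=\tau'$ for
all $\beta\geq\sqrt n/\tau'$, and smaller $\beta$ are covered by Step 2.
\qed

\section{The Peierls estimate.}\label{SecP}

Let us say that $S$ \emph{separates} two configurations if they disagree at $x$ and agree at $y$ for every edge of
$\partial S$. Given $g$ and $\sigma$, let $p(S)$ be the $\mu$-measure of the set of $\eta$ such that $S$ separates $\sigma$ and $\eta$.
This is a function of $\hat g$. Let
$$
Z'(S)=\sum_\eta\exp\beta H_{E(S)}(\eta),
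$$
where the sum is over all such $\eta$ that coincide with $\sigma$ outside of $S$. We write $\mu(\sigma_S)$ for the marginal
probability of $\sigma_S$ and, as above, $Y$ for the set of outer ends of $\partial S$. By the Markov property,
\begin{equation}
p(S)=Z'(S)\,e^{-\beta H_{E(S)}(\sigma)}\mu(\sigma_{S\cup Y})\leq Z'(S)\,e^{-\beta H_{E(S)}(\sigma)}\mu(\sigma_S).
\label{pS}
\end{equation}

Let us first compare $Z'(S)$ with $\Phi(S)$. In terms of $\hat g$, the edges of $\partial S$ enter $Z'(S)$ only through the
entries with a nonzero spin at $x$ and the zero spin at $y$. The sum $Z'(S)$ is increasing in these entries, and the density
(\ref{dens}) is decreasing in them. By the Harris inequality, applied conditionally on all other entries, replacing them by
independent standard Gaussian variables makes $Z'(S)$ stochastically larger. After that we can drop the restriction on $\eta$ in $S$ and
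use Gaussian concentration. Since $\Phi(S)$ takes the same value for $g$ and $\hat g$, we get, for $r>0$,
\begin{equation}
\p\bigl(\log Z'(S)>\Phi(S)+r\bigr)\leq\exp\Bigl(-\frac{r^2}{2\beta^2|\partial S|}\Bigr).
\label{Harris}
\end{equation}

Next, we will compare $-\log\mu(\sigma_S)$ with a sum of local terms, by revealing the spins from coarse grids to fine ones.
Fix $v\in V$. For $0\leq k\leq K$, the cubes $v+2^kz+[0,2^k)^d$, $z\in\Z^d$, will be called \emph{$k$-blocks}. Let
$$
\Gamma_k=\{x\in V: x_i\equiv v_i \ (\mathrm{mod}\ 2^k)\mbox{ for some }i\leq d\},
$$
and let $\Gamma_k=\emptyset$ for $k>K$. The sites of $\Gamma_l\setminus\Gamma_{l+1}$ are said to have level $l$. We order the sites
by decreasing level and, within each level, according to a fixed order of $V$ in which every block is an interval. We do this
in such a way that the orders for different $v$ are translates of each other. Let
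$$
j_x=-\log\mu\bigl(\sigma_x\,\big|\,\sigma_{x'},\ x'\mbox{ precedes }x\bigr)\geq0.
$$
Then $\sum_xj_x=-\log\mu(\sigma)$. If $\Av$ denotes the average over $v\in V$, translation invariance gives
\begin{equation}
\Av\,\e j_x=s.
\label{Avj}
\end{equation}
If $\nu_x$ are probability vectors on $\Z_q$ determined by $g$ and the spins preceding $x$, successive conditioning shows that
$\e\prod_{x\in S}\nu_x(\sigma_x)e^{j_x}=1$. We can take for $\nu_x$ either the conditional law given the preceding spins in $S$ or the
uniform law. By Markov's inequality, for any $S$,
\begin{equation}
\p\Bigl(\log\mu(\sigma_S)>-\sum_{x\in S}j_x+r\Bigr)\leq e^{-r},\qquad
\p\Bigl(\sum_{x\in S}j_x>n|S|+r\Bigr)\leq e^{-r}.
\label{mart}
\end{equation}
Thus, up to the errors in (\ref{Harris}) and (\ref{mart}), $\log p(S)$ is bounded by
$$
X(S)=\Phi(S)-\beta H_{E(S)}(\sigma)-\sum_{x\in S}j_x.
$$
Notice that $X(\emptyset)=X(V)=0$ and, by Lemma \ref{Lem3} and (\ref{Avj}),
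\begin{equation}
\Av\,\e X(S)\leq-\tau\beta\sqrt n\,|\partial S|.
\label{mean}
\end{equation}
We now bound the increments of $\bar X=X-\e X$.

\begin{lemma}\label{Lem4}
Let $S,S'$ be unions of $k$-blocks and let $\Delta=S\triangle S'$. For any integer $t\geq1$ and any $r>0$,
$$
\p\Bigl(|\bar X(S)-\bar X(S')|>n|\Delta\cap\Gamma_{k+t}|+r\Bigr)
\leq2\exp\Bigl(-\frac{cr^2}{\beta^2(k+2^{td})^2|\Delta|}\Bigr)+2e^{-r/4}.
$$
\end{lemma}
\textbf{Proof.} By Lemma \ref{Lem1}, $H_{E(S)}(\sigma)-H_{E(S')}(\sigma)$ is subgaussian with variance $2d|\Delta|$.
Let $\la\cdot\ra_\theta$ be the Gibbs average on $\Z_q^V$ with weights $\exp\beta(\theta K_S+(1-\theta)K_{S'})$. Up to a constant,
$$
\Phi(S)-\Phi(S')=\beta\int_0^1\e_z\la K_S-K_{S'}\ra_\theta\,d\theta.
$$
The difference $K_S-K_{S'}$ has at most $4d|\Delta|$ terms. By Lemma \ref{Lem1} for the interpolating model, its value at a sample
from that model is subgaussian with variance $4d|\Delta|$. By Jensen's inequality, $\Phi(S)-\Phi(S')$ is subgaussian with
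variance $4d\beta^2|\Delta|$.

It remains to consider the sums of $j_x$ over $B=S\setminus S'$ and $B=S'\setminus S$. The sum over $B\cap\Gamma_{k+t}$ is
nonnegative and has mean at most $n|B\cap\Gamma_{k+t}|$. By (\ref{mart}), it deviates from its mean by more than
$n|B\cap\Gamma_{k+t}|+r/4$ with probability at most $e^{-r/4}$.

Now fix a level $l<k+t$ and call the connected components of $V\setminus\Gamma_{l+1}$ cells. There is one cell in each
$(l+1)$-block if $l<K$, and the only cell is $V$ if $l=K$. No edge touches two different cells. For $W\subseteq V$, let
$$
F(W)=-\log\mu(\sigma_W\,|\,\sigma_{V\setminus W})
=\log\sum_{\eta}\exp\beta\sum_{e\in E(W)}\bigl(\hat g_e(\eta_e)-\hat g_e(0,0)\bigr),
$$
where $\eta$ runs over the configurations that vanish outside of $W$. This function depends only on $\hat g_{E(W)}$ and is
$C\beta|W|^{1/2}$-Lipschitz. If $x$ has level $l$ and $W$ consists of $x$ and the later sites of its cell then, by the Markov
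property, $j_x=F(W)-F(W\setminus\{x\})$. Therefore, a sum of $j_x$ over consecutive sites of level $l$ in one cell telescopes. It
is a $C\beta2^{ld/2}$-Lipschitz function of the entries of $\hat g$ on the edges touching this cell.

If $l<k$, the sum over the sites of level $l$ in $B$ consists of one such term for each cell in $B$, so it is
$C\beta|B|^{1/2}$-Lipschitz. If $l\geq k$, it consists of at most $2^{-kd}|B|$ such terms, one for each $k$-block, and at most
$2^{(l+1-k)d}$ of them belong to the same cell. In this case it is $C\beta2^{(l-k)d}|B|^{1/2}$-Lipschitz. Adding up the levels, the
sum over $B\setminus\Gamma_{k+t}$ is $C\beta(k+2^{td})|B|^{1/2}$-Lipschitz, and Lemma \ref{Lem1} finishes the proof.
\qed

Let us call $T\subseteq V$ a \emph{droplet of size $b$} if $T$ and $V\setminus T$ are connected, $|T|\leq|V|/2$ and
$|\partial T|=b\geq1$. By the isoperimetric inequality, $|T|\leq Cb^{d/(d-1)}$. Let $T_k$ be the union of the $k$-blocks more than
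half of whose sites are in $T$. Then $T_0=T$, and $T_k=\emptyset$ for $k\geq k_b$, where $k_b\leq K$ can be chosen
independently of $T$ so that $2^{k_b}\leq Cb^{1/2}$. The following is the counting argument of \cite{FFS}, adapted to the torus.

\begin{lemma}\label{Lem5}
We have $|T_k\triangle T_{k+1}|\leq C2^kb$. As $T$ runs over the droplets of size $b$ containing a given site, the pair
$(T_k,T_{k+1})$ takes at most $\exp(C(k+1)b2^{-k(d-1)})$ values.
\end{lemma}
\textbf{Proof.} In a $k$-block $B$, the smaller of $|B\cap T|$ and $|B\setminus T|$ is at most $C2^k$ times the number of edges
of $\partial T$ inside $B$. Hence $|T\triangle T_k|\leq C2^kb$, which gives the first statement.

Next, we claim that some walk of length at most $Cb$ starts at the given site and visits all ends of the edges of $\partial T$.
Call two edges adjacent if they belong to a common unit square, and suppose that a component of $\partial T$ has fewer
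than $L^{d-1}$ edges. It meets each unit square in an even number of edges, and it misses some straight loop around the torus
in each direction. These squares and loops generate all cycles modulo $2$, so the component is the boundary of a set. Since $T$
and $V\setminus T$ are connected, it must be all of $\partial T$. Thus, either $\partial T$ is connected or it has at most $b/L$
components, which can be joined by paths of length at most $dL$. The given site is within distance $Cb$ of $\partial T$, and
the claim follows.

The set $T_i\triangle T_{i+1}$ consists of at most $M=\lfloor Cb2^{-i(d-1)}\rfloor$ $i$-blocks. Each of them lies in an $(i+1)$-block
that contains an edge of $\partial T$, and so a point of the walk. If $M\geq1$, list these points in the order of the walk. Their
increments form a vector in $\Z^{dM}$ with $\ell_1$-norm at most $Cb$. Therefore, $T_i\triangle T_{i+1}$ takes at most
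$(C+Cb/M)^{dM}\leq e^{C(i+1)M}$ values. These sets for $i\geq k$ determine $(T_k,T_{k+1})$.
\qed

In the next lemma and below, sites are called \emph{$b$-distant} if their mutual distances exceed $Cb^2$. The constant is so large
that droplets of size $b$ containing different sites are disjoint and not adjacent.

\begin{lemma}\label{Lem6}
Let $x_1,\ldots,x_N$ be $b$-distant. Let ${\cal S}$ consist of the sets $T^1\cup\dots\cup T^N$, where $T^i\ni x_i$ are droplets of
size $b$, and of their complements. Then $|{\cal S}|\leq e^{CNb}$ and
$$
\p\Bigl(\max_{S\in{\cal S}}\log p(S)>-\frac\tau4\beta\sqrt n\,Nb\Bigr)\leq\exp\bigl(-cnNb^{1/8}\bigr).
$$
\end{lemma}
\textbf{Proof.} The bound on $|{\cal S}|$ is Lemma \ref{Lem5} with $k=0$. Let $w=\beta\sqrt n\,Nb$, so that $w\geq cnNb$. For
$S\in{\cal S}$, define $S_k$ by replacing each $T^i$ with $T^i_k$, and let $\Delta_k=S_k\triangle S_{k+1}$. Then
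$|\Delta_k|\leq C2^kNb$ and, since $S_{k_b}$ is $\emptyset$ or $V$,
$$
\bar X(S)=\sum_{k<k_b}\bigl(\bar X(S_k)-\bar X(S_{k+1})\bigr).
$$
Let $t_k=t_0+\lfloor k/(4d)\rfloor$ for an integer $t_0\geq1$, and consider the nonrandom quantity
$$
a_v(S)=\e X(S)+n\sum_{k<k_b}|\Delta_k\cap\Gamma_{k+t_k}|.
$$
The sets $\Delta_k$ and $\Gamma_{k+1}$ depend only on $v$ modulo $2^{k+1}$, and $|\Delta_k\cap\Gamma_{k+1}|\leq d2^{-k}|\Delta_k|$. Given
$v$ modulo $2^{k+1}$, a site of $\Gamma_{k+1}$ belongs to $\Gamma_{k+t_k}$ for at most a fraction $d2^{1-t_k}$ of the values of $v$.
Hence $\Av|\Delta_k\cap\Gamma_{k+t_k}|\leq C2^{-t_k}Nb$. By (\ref{mean}), we can fix $t_0=t_0(d)$ so that
\begin{equation}
\Av\,a_v(S)\leq-\tau w/2\quad\mbox{ for all }S\in{\cal S}.
\label{av}
\end{equation}

Let $Y_v=\max_{S\in{\cal S}}(\log p(S)-a_v(S))$. We claim that, for each $v$ and all $\lambda\geq\tau/8$,
\begin{equation}
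\p(Y_v>\lambda w)\leq\exp\bigl(-c\lambda nNb^{1/8}\bigr).
\label{tail}
\end{equation}
By (\ref{pS}), (\ref{Harris}) and (\ref{mart}), we have $\log p(S)\leq X(S)+\lambda w/2$ for all $S\in{\cal S}$, except with
probability $\exp(CNb-c\lambda nNb)$. Next, apply Lemma \ref{Lem4} to each pair $(S_k,S_{k+1})$ with $t=t_k$ and
$r=c\lambda w2^{-k/8}$, where $c$ is such that these values of $r$ add up to at most $\lambda w/2$. Since
$(k+2^{t_kd})^2\leq C2^{k/2}$, Lemma \ref{Lem5} shows that the total probability of the exceptional events for a given $k$ is at most
$$
4\exp\Bigl(C(k+1)Nb2^{-k(d-1)}-c\lambda nNb2^{-7k/4}\Bigr).
$$
Because $d-1\geq2$ and $n$ is large, the second term in the exponent dominates. Since $b2^{-7k_b/4}\geq cb^{1/8}$, summing over
$k<k_b$ proves (\ref{tail}).

Integrating (\ref{tail}) gives $\e(Y_v-\tau w/8)_+\leq w\exp(-cnNb^{1/8})$. By convexity the same holds for $\Av\,Y_v$ and, by
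Markov's inequality, $\Av\,Y_v\leq\tau w/4$ except with probability $\exp(-cnNb^{1/8})$. It remains to notice that
$\log p(S)\leq\Av\,Y_v-\tau w/2$ by (\ref{av}).
\qed

\section{Proof of Theorems \ref{Th1} and \ref{Th2}.}

Let $D=\{x:\sigma^1_x\neq\sigma^2_x\}$. Let $M_b^+$ be the union of the droplets of size $b$ that separate $\sigma^1$ and $\sigma^2$,
and let $M_b^-$ be the union of the droplets of size $b$ whose complements separate them. Let $M^\pm=\bigcup_bM_b^\pm$ and
$M=M^+\cup M^-$. Then
\begin{equation}
D\subseteq M^+\quad\mbox{ or }\quad V\setminus D\subseteq M^-.
\label{alt}
\end{equation}
Indeed, take $x\in D$ and $y\notin D$. Remove from $V$ the component of $D$ that contains $x$, and let $O$ be the component of
$y$ in what remains. Both $O$ and $S=V\setminus O$ are connected, and $S$ separates the replicas. One of them is a droplet, so
$x\in M^+$ or $y\in M^-$. This implies (\ref{alt}).

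By Lemma \ref{Lem6} and the union bound over ${\cal S}$, for either sign and any $b$-distant sites,
\begin{equation}
\p(x_1,\ldots,x_N\in M_b^\pm)\leq\pi_b^N,\quad\mbox{ where }\pi_b=\exp(-cnb^{1/8}).
\label{Npoint}
\end{equation}
We now fix $\eps=q^{-c}$ so that $8\sum_b\pi_b\leq\eps\leq1/10$.

\begin{lemma}\label{Lem7}
We have $\p(|M|>\eps|V|)\to0$ as $L\to\infty$. Moreover, there exists a sequence $\omega(\ell)\to0$, depending only on $d$ and $q$,
with the following property. If ${\cal E}={\cal E}_L$ are translation invariant events with probabilities bounded away from zero along
a subsequence then, along this subsequence, for any fixed cube $\Lambda$ of side $\ell$,
$$
\limsup_{L\to\infty}\p\bigl(|M\cap\Lambda|>\eps|\Lambda|\ \big|\ {\cal E}\bigr)\leq\omega(\ell).
$$
\end{lemma}
\textbf{Proof.} Let $\Lambda$ be a cube or all of $V$, and let $\rho_b^\pm=|M_b^\pm\cap\Lambda|/|\Lambda|$. By (\ref{Npoint}),
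$\e(\rho_b^\pm)^N\leq\pi_b^N+C_{b,N}/|\Lambda|$. Since $N$ is arbitrary, $\p(\rho_b^\pm>2\pi_b)\to0$ as $|\Lambda|\to\infty$. For any $B$,
$$
\p(|M\cap\Lambda|>\eps|\Lambda|)\leq\sum_{b\leq B,\,\pm}\p(\rho_b^\pm>2\pi_b)+\frac2\eps\sum_{b>B,\,\pm}\e\rho_b^\pm,
$$
and $\e\rho^\pm_b\leq\pi_b$. This proves the first statement.

The same argument proves the second statement once we know that (\ref{Npoint}) holds in the limit conditionally on ${\cal E}$;
the limit can be taken inside the last sum because its terms are at most $\pi_b/\p({\cal E})$. Fix $x_1,\ldots,x_N$ and let
$\rho$ be the fraction of the translates of this set that are contained in $M_b^\pm$. By (\ref{Npoint}),
$\e\rho^r\leq\pi_b^{Nr}+o(1)$ for every integer $r$. By translation invariance, the conditional probability in question equals
$\e(\rho\,|\,{\cal E})\leq(\e\rho^r/\p({\cal E}))^{1/r}$. It remains to let $L\to\infty$ and then $r\to\infty$.
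\qed

The next estimate is needed only for very large $\beta$, when $m$ is not much larger than $\eps$.

\begin{lemma}\label{Lem8}
For any site $x$ and any edge $e$, $\p(x\in M^+,\ \sigma^1_e\neq\sigma^2_e)\leq q^{-c}/\beta$.
\end{lemma}
\textbf{Proof.} Consider the function of $\hat g$ given by
$$
\varphi=\min\Bigl(1,\ \max_T\Bigl(\frac1\beta\log p(T)+\frac\tau4\sqrt n\,|\partial T|\Bigr)_+\Bigr),
$$
where the maximum is over all droplets containing $x$. By Lemma \ref{Lem6}, $\p(\varphi>0)\leq q^{-c}$. If $\varphi<1$ then the
conditional probability that $x\in M^+$ given $g$ and $\sigma^1$ is at most
$$
\sum_{b\geq1}\exp\bigl(Cb+\beta-\tau\beta\sqrt n\,b/4\bigr)\leq e^{-c\beta\sqrt n}\leq q^{-c}/\beta.
$$
Let $h=\hat g_e(0,0)$. The derivative of the logarithm of the density (\ref{dens}) in $h$ equals
$\beta\mu(\eta:\eta_e\neq\sigma_e)$, and $|\partial\log p(T)/\partial h|\leq\beta$. Integration by parts in $h$ gives
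$$
\beta\,\e\,\varphi I(\sigma^1_e\neq\sigma^2_e)=\e\Bigl(h\varphi-\frac{\partial\varphi}{\partial h}\Bigr)\leq\e(|h|+1)I(\varphi>0).
$$
Since $\e h^2\leq u^2+1\leq Cn$, the right hand side is at most $q^{-c}$ by the Cauchy-Schwarz inequality. This takes care of the
event $\varphi=1$.
\qed

\noindent\textbf{Proof of Theorem \ref{Th1}.} By (\ref{alt}) and Lemma \ref{Lem7}, with probability tending to one,
\begin{equation}
\mbox{either }\ D\subseteq M^+\mbox{ and }Q_{1,2}\geq1-\eps,\quad\mbox{ or }\ V\setminus D\subseteq M^-\mbox{ and }Q_{1,2}\leq\eps.
\label{two}
\end{equation}
This proves (\ref{gap}). By Lemma \ref{Lem2}, $\e(1-R_{1,2})=u/\beta$. In the second case of (\ref{two}), $1-R_{1,2}\geq1-\eps$. In the
first case, every edge on which the replicas differ has an end in $M^+$. Therefore, by Lemma \ref{Lem8}, as $L\to\infty$,
$$
(1-\eps)\,\p(Q_{1,2}\leq\eps)\leq\frac u\beta\leq\p(Q_{1,2}\leq\eps)+\frac{2q^{-c}}{\beta}+o(1).
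$$
Since $u/(\beta m)\to1$ and $u\to\infty$ as $q\to\infty$, uniformly in $\beta$, this proves (\ref{weight}).
\qed

\noindent\textbf{Proof of Theorem \ref{Th2}.} If $\beta\geq(1+\delta)\beta_c$ then, by Theorem \ref{Th1} with $\delta/2$ in place of
$\delta$, both events $\{R_{1,2}\leq\eps\}$ and $\{R_{1,2}\geq1-2\eps\}$ have probabilities bounded away from zero as $L\to\infty$. Using
(\ref{GG}) with $k=2$ and $k=3$, we get
$$
\mathrm{Var}\la R_{1,2}\ra=\frac13\Bigl(\e\la R_{1,2}^2\ra-(\e\la R_{1,2}\ra)^2\Bigr)+o(1),
$$
which proves the first statement. In any limit as in the second statement, $Q_{l,l'}=R_{l,l'}\in\{0,1\}$ and $\e R_{1,2}=1-m$.
Since $1-Q_{l,l'}$ satisfies the triangle inequality, $Q_{l,l'}=1$ is an equivalence relation. By (\ref{GG}), given the partition of
the first $k$ replicas, the next one joins a given class of size $k_1$ with probability $(k_1-m)/k$. This rule characterizes the partition
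generated by sampling from $PD(m)$ (see \cite{Pitman}).
\qed

\section{Proof of Theorem \ref{Th3}.}

Let us pass to a subsequence along which the array $(R_{l,l'})$ converges in distribution. By the Dovbysh-Sudakov representation
(see \cite{PBook}), in the limit $R_{l,l'}=\xi^l\cdot\xi^{l'}$ for $l\neq l'$, where $(\xi^l)$ is an i.i.d. sample from a random
measure $G$ on the unit ball of a Hilbert space. By (\ref{gap}), all scalar products of points in the support of $G$, including their
squared norms, belong to $[0,\eps]\cup[1-2\eps,1]$. Let us call a point $\xi$ of the support \emph{frozen} if $|\xi|^2>1/2$.

\begin{lemma}\label{Lem9}
The frozen points are atoms of $G$, and the scalar product of two different ones is at most $\eps$. With positive probability
there are infinitely many of them.
\end{lemma}
\textbf{Proof.} We use the exchange argument of disagreement percolation \cite{vdB}. Exchanging $\sigma^1$ and $\sigma^2$ on one
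connected component $D'$ of $D$ preserves $D$ and $H(\sigma^1)+H(\sigma^2)$. It changes the sign of the contribution of $E(D')$ to
$R_{1,3}-R_{2,3}$ and leaves the other contributions unchanged. Hence
$$
\e\bigl((R_{1,3}-R_{2,3})^2\,\big|\,D\bigr)\leq\frac{4}{|V|^2}\sum_{D'}|D'|^2.
$$
In the first case of (\ref{two}), each component $D'$ lies in a separating droplet. By (\ref{Npoint}) with $N=1$, the
expectation of the right hand side on this event tends to zero. In the limit, $\xi^1\cdot\xi^2>1/2$ therefore implies that $\xi^1-\xi^2$ is
orthogonal to the support of $G$, so that $\xi^1=\xi^2$. Applying this to small balls around frozen points proves the first statement.

Let $f=I(R_{1,2}>1/2)$. By (\ref{GG}), in the limit, $\e f(R_{1,2}-R_{1,3})=\mathrm{Cov}(f,R_{1,2})/2>0$. It follows that
\begin{equation}
\p(R_{1,2}>1/2>R_{1,3})>0,
\label{three}
\end{equation}
since otherwise $f=I(R_{1,3}>1/2)$ almost surely and the expectation would vanish by symmetry.

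Now we use stochastic stability. Adding to $\beta H$ an independent copy of $t|E|^{-1/2}H$ is the same as replacing $\beta$
by $\beta'=(\beta^2+t^2/|E|)^{1/2}$. The total variation distance between the laws of $\beta g$ and $\beta'g$ tends to zero, since
these vectors have dimension $q^2|E|$ and $\beta'/\beta=1+O(|E|^{-1})$. Tilting by a Gaussian field is continuous with respect to
the law of the overlap array (see \cite{ACh}). Therefore, the limiting law of the array does not change if $G$ is tilted by the density
proportional to
$$
\exp\bigl(tz(\xi)+t^2(1-|\xi|^2)/2\bigr),
$$
where $z$ is an independent Gaussian field with covariance $\xi\cdot\xi'$. Suppose that the number of frozen points is almost
surely finite, and let $t\to\infty$. If the other points have positive mass then, by Jensen's inequality, their total weight is
at least $\exp(t^2(1-\eps)/2-O(t))$, while that of the frozen points is at most $\exp(t^2\eps+O(t))$. Otherwise, the tilted measure
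concentrates on a single atom. In both cases the tilted probability of the event in (\ref{three}) tends to zero, which is a contradiction.
\qed

\noindent\textbf{Proof of Theorem \ref{Th3}.} Consider $2k$ replicas and call $2i-1$ and $2i$ partners. Let ${\cal E}$ be the event
that $Q_{l,l'}>1/2$ for partners and $Q_{l,l'}<1/2$ for all other pairs. By Lemma \ref{Lem9}, its probability is bounded away
from zero along our subsequence. Let $\p_\beta$ be a local weak limit of the conditional laws of $(g,\sigma^1,\ldots,\sigma^{2k})$
given ${\cal E}$. This is a translation invariant law on $\Z^d$ with the following three properties.

First, the marginal of $g$ is translation invariant and absolutely continuous with respect to the i.i.d. Gaussian law. By
ergodicity, it is equal to this law.

Second, given $g$, the law of the spins is a Gibbs state for $2k$ uncoupled copies of the model. Indeed, resampling the replicas in a
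fixed box from their conditional Gibbs distributions preserves $\p$ and, by (\ref{gap}), changes the indicator of ${\cal E}$ with
probability tending to zero.

Third, by (\ref{two}) and Lemma \ref{Lem7}, the probability that two partners disagree on more than a fraction $\eps$ of a cube
of side $\ell$ is at most $\omega(\ell)$. The same bound holds for the probability that two replicas that are not partners agree on more than a
fraction $\eps$ of the cube. By the ergodic theorem, the densities of agreement exist almost surely, and they are at least $1-\eps$ for
partners and at most $\eps$ for other pairs.

Every Gibbs state is a mixture of extremal ones, and the extremal states of uncoupled copies are products of pure states
(see Chapter 7 in \cite{Georgii}). Thus, for almost every $g$, there exist pure states $\mu_1,\ldots,\mu_{2k}$ such that these
bounds on the densities hold almost surely under their product. The states $\mu_2,\mu_4,\ldots,\mu_{2k}$ are as required, because two samples
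from $\mu_{2i}$ can both be compared with one sample from $\mu_{2i-1}$.

Finally, recall that $q_0$ and $\omega$ do not depend on $\beta$, and take a weak limit of $\p_\beta$ as $\beta\to\infty$. The first and
third properties hold for the limit as well. By the second property, the $\p_\beta$-probability that a change of $\sigma^l$ in a finite set
$\Lambda$ increases $H$ by more than $r>0$ is at most $q^{|\Lambda|}e^{-\beta r}$. This event is open, so in the limit it has probability zero.
Therefore, in the limit $\sigma^2,\sigma^4,\ldots,\sigma^{2k}$ are ground states, which finishes the proof.
\qed

\end{document}
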